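# The geodesic X-ray transform on non-trapping manifolds need not be injective

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a smooth non-trapping metric on the ball, Euclidean near the boundary, whose geodesic X-ray transform has an infinite dimensional kernel in $C_0^\infty$. This disproves, in those dimensions, the injectivity conjecture for non-trapping manifolds with strictly convex boundary. For the same metric, singularities of every order cancel exactly, and solenoidal injectivity fails for tensors of every order.

## 1. Introduction

Let $(M,g)$ be a compact Riemannian manifold with strictly convex boundary. Assume that it is non-trapping, that is, all its geodesics have finite length. We ask whether the integrals
$$Xf(\gamma)=\int_\gamma f\,ds$$
over all maximal geodesics determine $f$. It has been conjectured that they do, regardless of conjugate points; see [15, Conjecture 1.3] for surfaces and [9] for arbitrary dimension. We show that the conjecture is false in every dimension $n\ge3$.

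Without conjugate points, injectivity follows from the energy method of Mukhometov [14]; see [16, 18]. Stefanov and Uhlmann [19] obtained generic injectivity when enough geodesics are free of conjugate points. In [20] they described the contribution of a fold caustic to $X^*X$, with the aim of deciding whether the inversion problem is Fredholm and how large the kernel is. They found a cancellation of singularities for $n=2$, and microlocal invertibility for $n\ge3$ under a graph condition. This analysis was extended to other conjugate points in [13, 8].

For $n\ge3$, Uhlmann and Vasy [21] proved injectivity under a convex foliation condition; see also [17]. That condition can fail even on simple manifolds [1]. The conjecture holds for analytic surfaces [12]. The familiar examples with a kernel either have trapped geodesics, as a large spherical cap does, or involve a weight [5]. We refer to [10] for a recent survey.

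Our construction borrows several ideas. Rescaling the radial coordinate of a lens by $1+b$, and undoing this with $1-b$, is Zoll's device; see [4]. The use of commutators to control supports comes from the proofs of simplicity of transformation groups [7, 2]. Approximation of Hamiltonian maps by shears and by mechanical systems is studied in [3, 11], and realization of symplectic maps by Finsler metrics in [6]. Here we need Riemannian metrics, exact identities on open sets of geodesics, and control of all the remaining geodesics.

## 2. Formulation of the main result

**Theorem 2.1.** *Let $n\ge3$. There exist a smooth non-trapping metric $g$ on $\mathbf R^n$, Euclidean outside a compact set, a Euclidean ball $B$, and isometric embeddings $j_1,\dots,j_{2^n}:B\to(\mathbf R^n,g)$ with disjoint images, having the following property. For every oriented chord $\ell$ of $B$, every oriented geodesic contains as many of the segments $j_i(\ell)$ with $i$ even as with $i$ odd.*

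Let $M$ be a large ball. It is non-trapping and has strictly convex boundary.

**Corollary 2.1.** *On $(M,g)$:*

*(a) The kernel of $X$ in $C_0^\infty(M^{\rm int})$ is infinite dimensional.*

*(b) Every distribution with compact support in $j_1(B)$ is the restriction of some $f\in\mathcal E'(M^{\rm int})$ with $Xf=0$.*

*(c) There is no estimate $\|f\|_{H^s}\le C\|Xf\|+C\|f\|_{H^{s'}}$ with $s'<s$, whatever norm is used for $Xf$.*

*(d) The ray transform is not solenoidally injective on symmetric tensors of any order.*

*Proof.* For a smooth function or symmetric tensor field $f_0$ with compact support in $B$, set
$$f=\sum_i(-1)^i(j_i)_*f_0 .$$
Then $Xf=0$ by the theorem. This gives (a), and (b) follows by continuity. The estimate in (c) would make the kernel finite dimensional. For (d), choose $f_0$ violating the Saint Venant conditions [18]. Then $f$ is not potential, even in $j_1(B)$. ∎

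**Remark 2.1.** The assumption $n\ge3$ is essential for Proposition 3.1. We make no claim about surfaces.

### 2.1. Sketch of the construction

Two refracting mirrors face each other across a long tube, and each contains $2^{n-1}$ copies of $B$, indexed by the vertices of a cube. A chord nearly parallel to the tube is imaged onto the corresponding chord in the opposite mirror. A chord whose $k$-th transversal component is not small is imaged, after several round trips, onto the chord at the adjacent vertex in the $k$-th direction. Trapping is excluded by a momentum $G$ that increases along geodesics, except on a set where we know the dynamics.

Sections 3 and 4 show which maps a tube can realize. Section 5 describes the mirror, Section 6 arranges the imaging, and Section 7 proves that the metric is non-trapping.

## 3. Tubes and their transfer maps

### 3.1. Notation

Set $m=n-1$. Write $\mathbf x=(x,y)\in\mathbf R\times\mathbf R^m$ and $z=y_m$, and let $e_0,\dots,e_m$ be the standard basis. The line $y=0$ is the *axis*. A line through $(0,y)$ with unit direction $\theta=(\theta_0,\eta)$, $\theta_0>0$, is represented by its *state* $s=(y,\eta)$.

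We denote by $\exp H$ the time one map of $\dot y=H_\eta$, $\dot\eta=-H_y$. If $H$ depends on $\theta$ only, then $\exp H$ translates each line by the gradient of any extension of $H$. Put
$$T^t=\exp(-t\theta_0):(y,\eta)\mapsto(y+t\eta/\theta_0,\eta),\qquad R(y,\eta)=(y,-\eta).$$
Thus $T=T^1$ is free flight, and $R$ reflects a line in $x=0$ and reverses its orientation.

The state of a geodesic crossing a plane $x=\text{const}$ is $(y,\eta)$, where $\eta$ is the momentum dual to $y$ and the geodesic is oriented so that $\dot x>0$. A *box* is a set $[a,b]\times[-1,1]^m$. Its faces $x=a,b$ are the *ends*, and the rest of its boundary is the *side*. A *channel* is a metric on a box, Euclidean near the ends, for which the axis is a geodesic. Its *transfer map*, defined near $0$, takes the state at $x=a$ to the state at $x=b$.

### 3.2. An invariant relay

**Lemma 3.1.** *Let $\tau$ be smooth and positive near $E_0>0$. There is a smooth $\mu(w)$ on an interval $[0,w_1]$, with $\mu(0)=0$, $\mu'>0$ for $w>0$ and $\mu(w_1)>E_0$, such that*
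$$\int(E-\mu(w))_+^{-1/2}dw=\tau(E)\quad\text{for $E$ near $E_0$.}$$
*We can require either that $\mu$ be flat at $0$ or that $\mu'(0)>0$.*

*Proof.* Start with any $\mu$ having the required behavior at $0$, and rescale $w$ so that its integral $\tau_0$ is less than $\tau$ near $E_0$. Let $\tau_1=(\tau-\tau_0)\chi((E-E_0)/\varepsilon)$, where $\chi$ increases from $0$ to $1$ on $[-2,-1]$. By Abel's inversion formula, it suffices to add
$$\frac1\pi\int_0^\mu\tau_1'(E)(\mu-E)^{-1/2}dE$$
to $dw/d\mu$. This term vanishes for $\mu\le E_0-2\varepsilon$, and is at least $-C\sqrt\varepsilon$ for $\mu\le E_0+\varepsilon$. So $dw/d\mu$ stays positive for small $\varepsilon$. ∎

**Proposition 3.1.** *There is a channel, independent of $z$, with transfer map $T^{-1}$.*

We call it the *relay*.

*Proof.* Let $\nu=(e_0+e_1)/\sqrt2$, $w=\nu\cdot\mathbf x$ and $\theta_\nu=\nu\cdot\theta$. Since $n\ge3$, $w$ is independent of $z$. Split covectors as $\xi_\nu\nu+\xi'$ with $\xi'\perp\nu$. A *wall* is a metric whose unit covectors satisfy
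$$\xi_\nu^2+|\xi'|^2+\mu(w)K^2=1.$$
Here $\mu=0$ for $w\le0$, and either $K=1$ or $K=l\cdot\xi'$, with $l\perp\nu$ and $l\cdot e_0>0$. When $K=1$ we use only the region $\mu<1$.

The momentum $\xi'$ is conserved. A ray with direction $\theta$ near $e_0$ returns to $w=0$ with the reflected direction, displaced by $-\partial S/\partial\xi'$, where
$$S=K\varsigma(\theta_\nu/K),\qquad \varsigma(v)=2\int(v^2-\mu(w))_+^{1/2}dw.\tag{3.1}$$
By Lemma 3.1, $\varsigma'$ can be any positive germ.

Reflect the outgoing rays in $w=0$ and translate them along that plane so that the axis goes to itself. This identification preserves $\partial_z$. The resulting map of lines is $\exp(-S+a\cdot\theta)$, where $a\perp\nu$ makes $e_0$ a critical point on the sphere. An additive constant in $\varsigma$ has no effect on it. Suppose $F=Kf(\theta_\nu/K)$ is critical at $e_0$, and $f'$ vanishes there. Taking $S=-F+b\theta_\nu/\sqrt2$ with $b>0$, we obtain the map $\exp(F-b\theta_0)$.

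Choose an orthonormal basis $l_1,\dots,l_m$ of $\nu^\perp$ with $c_k=\sqrt2\,l_k\cdot e_0>0$. On the unit sphere,
$$\Big(\theta_\nu+\frac1{2\theta_\nu}\Big)-\sum_{k=1}^m\frac{(l_k\cdot\theta-c_k\theta_\nu)^2}{2\theta_\nu}=\sqrt2\,\theta_0.\tag{3.2}$$
This follows from $\sum(l_k\cdot\theta)^2=1-\theta_\nu^2$, $\sum c_kl_k\cdot\theta=\sqrt2\theta_0-\theta_\nu$ and $\sum c_k^2=1$. Every real multiple of each of the $n$ terms on the left is an allowed $F$.

Join thin neighborhoods of the central rays of the corresponding walls by Euclidean pieces, using each wall twice. We regard the result as an abstract manifold. All the maps involved commute, so by (3.2) we can make the total map equal to $\exp\theta_0=T^{-1}$.

The Killing field $\partial_z$ is non-zero and orthogonal to the central geodesic. Complete it and the tangent of that geodesic to a frame which is standard near both ends. This is possible because the number of reflections is even. Exponentiate the added vectors, and then flow along $\partial_z$. This gives coordinates in which the metric is independent of $z$ and Euclidean near the ends. Extend it to a box by a cutoff independent of $z$. ∎

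### 3.3. Elementary Hamiltonians

Let $\Pi$ be $\mathbf R^n$ or a plane spanned by $e_0$ and a unit vector $e\perp e_0$. Let $\lambda$ be the length of the projection of $\theta$ to $\Pi$. For $o\in\Pi$ with $|o|\le1$, let $d_o$ be the distance from $o$ to the projected line. When $\Pi$ is a plane, let $\varphi$ be the angle from $e_0$ to that line, and $p=(e\cdot y)\cos\varphi$ its signed distance from the origin.

We call the following Hamiltonians *elementary*:

- **(L)** $\lambda f(d_o)$, with $f$ smooth and even;
- **(W)** $f(\theta_0+\eta_1)$, and $\lambda f(\varphi)$ for $e=e_1$, with $f$ smooth.

**Lemma 3.2.** *There are three channels independent of $z$, with transfer map the identity, and a neighborhood $\mathcal O$ of $0$, with the following property. If $A$ is elementary and $t$ is small, then $\exp(tA)$ is, on $\mathcal O$, the transfer map of a perturbation of one of them. The perturbation is $O(t)$ in $C^\infty$ and is supported in a fixed compact subset of the interior of the box.*

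*Proof.* For (L), take a Euclidean piece $|x|\le5$ with five relays on each side. We may assume $\operatorname{supp}f\subset[-3,3]$. In polar coordinates on $\Pi$ centered at $o$, replace $dr$ by $(1-tb(r))dr$. The radial action changes by
$$-2t\lambda\int_{d_o}^\infty b(r)\sqrt{r^2-d_o^2}\,\frac{dr}r .$$
By separation of variables, the map of lines is the time one map of minus this change. It equals $\exp(tA)$ if $-f'(d)/d$ is the Radon transform of the radial function $b(r)/r^2$ in the plane. Abel inversion gives a smooth, even, compactly supported $b/r^2$, so the metric is smooth at $o$.

For (W), take two walls with $F=0$ and total map $T$, followed by a relay. Use $K=1$ for the first kind of Hamiltonian and $l=(e_0-e_1)/\sqrt2$ for the second. In one wall replace $dw$ by $(1-tb(w))dw$. This changes (3.1) linearly in $t$, and Abel inversion again determines $b$.

In all cases, cut off the perturbation away from the axis. ∎

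### 3.4. The group $\Gamma$

Along a unit speed geodesic set $G=g(\partial_z,\dot\gamma)$. Then
$$\dot G=\tfrac12(\partial_zg)(\dot\gamma,\dot\gamma).\tag{3.3}$$
The increment of $G$ along a segment is its *gain*, and is independent of the orientation. A negative gain is a *loss*. We call $g$ *monotone* where $\partial_zg\ge0$ and *strictly monotone* where $\partial_zg>0$.

Fix a smooth $q$ with $q(t)=0$ for $t\le0$, $0<q'(t)\le1$ for $t>0$, and $q(t)\ge t-1$. For a positive function $r(x)$ put
$$\omega_r=z\,q(|y|-r(x)).$$
Multiplying a metric independent of $z$ by $e^{2\omega_r}$ leaves it unchanged in the *core* $|y|\le r(x)$ and makes it strictly monotone elsewhere.

Fix a small constant $r_0$. We require that in the finitely many channels above, geodesics staying in $|y|\le r_0$ run from end to end with the stated transfer map. From now on these channels and their perturbations are multiplied by $e^{2\omega_{r_0}}$. We shrink $\mathcal O$ so that its geodesics stay inside the core.

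**Definition 3.1.** A *tube* is a metric on a box that equals $e^{2\omega_{r_0}}|d\mathbf x|^2$ near the ends, is strictly monotone near the side, and has no geodesic of infinite length. A *passage* is a non-constant geodesic segment with endpoints on the boundary, not contained in an end. A *transit* is a passage that joins the two ends without touching the side. Its *initial state* is its state at the left end.

The *aperture* of radius $r<r_0$ is a Euclidean piece $|x|\le1$ between two relays, with the core narrowed to radius $r+(r_0-r)b(x)$. Here $0\le b\le1$ is even, vanishes near $0$ and equals $1$ near $\pm1$. Let $\mathcal A_r$ be the set of initial states of its transits with zero gain. For small $r$ these sets are compact and $R$-invariant. The sets $\mathcal A_{r'}$ with $r'>r$ form a neighborhood basis of $\mathcal A_r$.

Fix $r_1\ll r_0$ with $\mathcal A_{2r_1}\subset\mathcal O$. Set $\mathcal A=\mathcal A_{r_1}$, and fix an open ball $\mathcal B$ centered at $0$ with closure in the interior of $\mathcal A$.

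**Definition 3.2.** A tube *realizes* a symplectomorphism $\phi$ with compact support in $\mathcal B$ if:

- **(T1)** every $s$ near $\mathcal A$ is the initial state of a transit with final state $\phi(s)$;
- **(T2)** passages other than transits have positive gain, and transits with initial state outside $\mathcal B$ have non-negative gain.

Let $\Gamma$ be the set of $\phi$ such that both $\phi$ and $\phi^{-1}$ are realized.

Apertures with $r>r_1$ and the unperturbed tubes of Lemma 3.2 realize the identity.

**Lemma 3.3.** *$\Gamma$ is a group, and $R\Gamma R=\Gamma$.*

*Proof.* The mirror image of a tube realizing $\phi$ realizes $R\phi^{-1}R$.

Now join two tubes. The junction is totally geodesic. A geodesic contained in it reaches the side in both directions, with positive gain. Any other passage splits into finitely many passages of the two tubes. If one of these is a transit with state in $\mathcal B$, then by (T1) so is the whole passage. Otherwise all the gains are non-negative, and (T2) follows.

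A geodesic of infinite length would produce a recurrent one. This would cross the junction infinitely often, with positive gain between consecutive crossings, which contradicts recurrence. ∎

**Lemma 3.4.** *Fix $\phi_0,\dots,\phi_N\in\Gamma$. Let $a_i=\exp(t_iA_i)$ with $A_i$ elementary, and suppose that on $\mathcal A_{2r_1}$ the map*
$$\phi=\phi_0a_1\phi_1\cdots a_N\phi_N$$
*is the identity outside a compact subset of $\mathcal B$. If the perturbations corresponding to the $a_i^{\pm1}$ are small enough in $C^2$, then $\phi\in\Gamma$.*

*Proof.* Choose $r\in(r_1,2r_1)$ so that (T1) holds near $\mathcal A_r$ for each $\phi_i$. Join the tubes for the $\phi_i$ and the unperturbed tubes for the $a_i$ in the appropriate order, and add an aperture of radius $r$ at each end. By the preceding proof, every passage of the result has positive gain, except for transits with initial state in $\mathcal A_r$.

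Now make the perturbations. By compactness, the lengths of geodesics remain uniformly bounded. Property (T1) is clear. States near $\mathcal A_r$ still give transits. If such a state is outside $\mathcal B$, the part between the apertures acts as the identity, so the gain is non-negative.

Any passage violating (T2) must meet the support of a perturbation. If there were such passages for arbitrarily small perturbations, a subsequence would converge to an unperturbed passage with non-positive gain. The limit is a transit with state in $\mathcal A_r$, which contradicts the previous paragraph. The same argument applies to $\phi^{-1}$. ∎

## 4. Flexibility of the group $\Gamma$

For $U$ open, let $\Gamma(U)$ consist of the elements of $\Gamma$ with compact support in $U$. Let $\operatorname{Ham}(U)$ consist of the time one maps of time dependent Hamiltonians with compact support in $U$. We write
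$$[a,h]=ah^{-1}a^{-1}h .$$
This map equals $a$ at every point $s$ with $h(s)\notin\operatorname{supp}a$, and
$$\operatorname{supp}[a,h]\subset(\operatorname{supp}h\cup a\operatorname{supp}h)\cap(\operatorname{supp}a\cup h^{-1}\operatorname{supp}a).\tag{4.1}$$

### 4.1. Approximation

**Proposition 4.1.** *For $U\subset\mathcal B$ open, every element of $\operatorname{Ham}(U)$ is a uniform limit of elements of $\Gamma(U)$.*

*Proof.* *Step 1: every $s\in U$ is moved by some element of $\Gamma(U)$.*

Take $\Pi=\mathbf R^n$. For a fixed line, $d_o^2$ is a quadratic polynomial in $o$ that determines the line. Choose $o_0,\dots,o_N$ off the line $s$ so that quadratic polynomials are determined by their values there. For small $\varepsilon$, the inequalities $|d_{o_j}-d_{o_j}(s)|\le2\varepsilon$ confine a line to a compact subset of $U$. This remains true if the $o_j$ are moved slightly.

Let $a_j$ be a short flow of type (L) that moves $s$ and is supported in $|d_{o_j}-d_{o_j}(s)|<\varepsilon$. Set $h_0=a_0$ and $h_j=[a_j,h_{j-1}]$. If $h_{j-1}(s)\ne s$, we can move $o_j$ slightly and narrow the support of $a_j$ so that it misses $h_{j-1}(s)$. Then $h_j(s)=a_j(s)\ne s$. If all the flows are short enough, (4.1) and Lemma 3.4 give $h_N\in\Gamma(U)$.

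*Step 2: elementary Hamiltonians and their Poisson brackets span a dense subspace of $C^\infty(\mathcal B)$.*

Let $\Pi$ be a plane. Expanding $\lambda d_o^{2j}$ in powers of $o$ gives all functions $\lambda p^a\sin^b\varphi\cos^c\varphi$ with $a+b+c$ even. Those with $a=0$ approximate every $\lambda f(\varphi)$, in particular $\theta_0(e\cdot\eta/\theta_0)^j$. Varying $e$, we approximate every smooth $F(\eta)$. The bracket of $F$ with $\lambda(p\cos\varphi)^{j+1}$ is $(e\cdot y)^j\partial_eF$ times a non-vanishing function of $\eta$. Such functions span a dense subspace.

*Step 3.* Let $\mathfrak g\subset C_0^\infty(U)$ be the vector space of initial Hamiltonians of smooth paths in $\Gamma(U)$ starting at the identity. Take $h\in\Gamma(U)$, elementary $A$ and $A'$, and $b=\exp(t'A')$ with $t'$ small. By Lemma 3.4, the path $[b\exp(tA)b^{-1},h]$ lies in $\Gamma(U)$ for small $t$. Hence $F-F\circ h\in\mathfrak g$ for $F=A\circ b^{-1}$. Differentiating in $t'$ and using Step 2, we get $F-F\circ h\in\overline{\mathfrak g}$ for every smooth $F$.

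A distribution annihilating $\mathfrak g$ is therefore invariant under $\Gamma(U)$. It is then annihilated by the Hamiltonian fields of all elements of $\overline{\mathfrak g}$. By Step 1, the fields of the functions $F-F\circ h$ span every tangent space, so the distribution is locally constant. By the Hahn–Banach theorem, $\overline{\mathfrak g}$ contains every function with mean zero on each component of $U$.

If a path $\phi_t$ has initial Hamiltonian $H$, then $(\phi_{1/N})^N\to\exp H$. Subdividing time, we obtain the proposition for Hamiltonians with mean zero on each component. Any other isotopy is reduced to this case by composing it with isotopies supported in finitely many arbitrarily small balls. ∎

### 4.2. Admissible maps

Set $\mathcal B_2=\mathcal B/10$, $\mathcal B_1=\mathcal B/20$ and $\Gamma_1=\Gamma(\mathcal B_1)\cap\operatorname{Ham}(\mathcal B_1)$.

A map is *admissible* near a compact set if it agrees there with an element of $\Gamma_1$. A function $A$ is *admissible* near that set if, for small times, some isotopy in $\Gamma_1$ has a Hamiltonian supported in $\mathcal B_1$ and equal to $A$ near the set.

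Admissibility of maps is preserved by composition, inversion and conjugation by $R$. Admissibility of functions is preserved by composition with admissible maps and by sums of Poisson commuting functions. The flow of a function that is admissible along the trajectories is admissible.

**Lemma 4.1.** *There is a ball $\mathcal B_0$ centered at $0$ on which all elementary Hamiltonians are admissible.*

*Proof.* An elementary $A$ is a positive factor times an arbitrary function of one of $d_o^2$, $\theta_0+\eta_1$, $\varphi$. These variables form a compact family of non-constant analytic functions. So if $\mathcal B_0$ is small, we can modify $A$ outside $3\mathcal B_0$, keeping it elementary, so that it vanishes on a translate of $3\mathcal B_0$ inside $\mathcal B_1$. By Proposition 4.1, some $h\in\Gamma(\mathcal B_1)$ maps $2\mathcal B_0$ into that translate. By Lemma 3.4, $[\exp(tA),h]$ is the required isotopy. ∎

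We record some maps that are admissible near $0$. The maps $T^t$ are, since $\theta_0=\lambda\cos\varphi$. If $\Pi$ is a plane and $o$ is off the axis, then $\lambda d_o$ generates the rotations of $\Pi$ about $o$. These rotations generate the group of rigid motions, so rotations about the axis are admissible near $0$. Consequently $f(\theta_0+e\cdot\eta)$ and $\lambda f(\varphi)$ are admissible near $0$ for every $e$.

Let $\Pi$ be a plane. Let $y^\perp$ be the component orthogonal to $\Pi$ of the point of a line whose projection is closest to the origin, and let $\theta^\perp$ be that component of $\theta$. Up to an exact form, the Liouville form is $-\lambda p\,d\varphi+\theta^\perp\cdot dy^\perp$. Therefore
$$\Big(\sqrt\lambda\,p,\ \ y^\perp+\frac{p\varphi}{2\lambda}\theta^\perp;\ \ \sqrt\lambda\,\varphi,\ \ \theta^\perp\Big)$$
are symplectic coordinates. They are tangent to $(y,\eta)$ at $0$, and $R$ keeps its form in them. The flows of $\lambda p^2$ and $\lambda\varphi^2$ generate the linear action of $SL_2(\mathbf R)$ on the first pair, so this action is admissible near $0$. In particular $\lambda p$, which generates rotation about the origin, is admissible.

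Given $\varrho>0$, let $u_k$ be the element $(p,\varphi)\mapsto(\varrho\varphi,-p/\varrho)$ of this action for $e=e_k$. Let $\pi_k$ change the signs of $y_k$ and $\eta_k$. Then $u_k$ commutes with every $\pi_l$, and $u_kRu_k^{-1}=\pi_kR$. Hence $U=u_1\cdots u_m$ satisfies
$$U\sigma_0U^{-1}=R,\quad\text{where }\sigma_0(y,\eta)=(-y,\eta),\qquad dU_0(y,\eta)=(\varrho\eta,-y/\varrho).\tag{4.2}$$

### 4.3. Approximation with interpolation

**Lemma 4.2.** *Let $D\subset\mathcal B_1$ be a point or a closed Lagrangian disc. If $\psi\in\operatorname{Ham}(\mathcal B_1)$ is admissible near $D$, then it is a uniform limit of elements of $\Gamma(\mathcal B_1)$ that equal $\psi$ on a fixed neighborhood of $D$.*

*Proof.* Suppose a Hamiltonian isotopy ends at a map $\phi$ that is the identity near $s$. The orbit of $s$ has an action, and the differentials along it form a loop in $Sp(2m)$, which has a Maslov index. Both numbers are locally constant in $s$, additive, and invariant under conjugation.

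If both vanish, then $\phi\in\operatorname{Ham}(\mathcal B_1\setminus\{s\})$. Indeed, the loop of $1$-jets at $s$ is contractible, so the isotopy can be deformed to fix that jet. Cutting off generating functions then makes it the identity near $s$. Its Hamiltonian is now a constant $c(t)$ near $s$, with $\int c\,dt=0$. Composing with the loop generated by $-c(t)\chi$, where $\chi=1$ near $s$, removes the constant.

All values of the two numbers occur for elements of $\Gamma_1$ that are the identity near $0$: use loops in the $SL_2$ action, and constant Hamiltonians. Moreover, $D$ can be contracted into an arbitrarily small ball by a Hamiltonian isotopy supported in any given neighborhood of $D$. By Proposition 4.1 and conjugation, all values also occur for elements of $\Gamma_1$ that are the identity near $D$.

We can thus write $\psi=\psi_1\phi$, where $\psi_1\in\Gamma_1$ and $\phi$ is the identity near $D$ with both numbers zero. Then $\phi\in\operatorname{Ham}(\mathcal B_1\setminus\{s\})$ for a point $s\in D$. Conjugating by a contraction of $D$ towards $s$, supported where $\phi$ is the identity, gives $\phi\in\operatorname{Ham}(\mathcal B_1\setminus D)$. Apply Proposition 4.1 to $\phi$. ∎

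A function $H$ is *odd* if $H\circ R=-H$. Its flow commutes with $R$ and preserves $\{\eta=0\}$.

**Lemma 4.3.** *Let $K_1,K_2\subset\mathcal B_1$ be compact, and suppose some element of $\operatorname{Ham}(\mathcal B_2\setminus K_2)$ moves $K_1$ off $\overline{\mathcal B}_1$. Let $H\in C_0^\infty(\mathcal B_1\setminus K_2)$ be admissible near $\exp(tH)K_1$ for $0\le t\le1$.*

*(a) The map $\exp H$ is a uniform limit of elements of $\Gamma$ that equal it near $K_1\cup K_2$.*

*(b) If $H$ is odd, $RK_i=K_i$ and $\beta>0$, these elements can be chosen to commute with $R$ on $\{|\eta|\ge\beta\}$.*

*Proof.* We first treat $\exp(tH)$ for small $t$. Let $a_t$ be the isotopy given by admissibility. By Proposition 4.1, some $h\in\Gamma(\mathcal B_2\setminus K_2)$ moves $K_1$ off $\overline{\mathcal B}_1$. The Hamiltonian of $[a_t,h]$ equals $H$ on a fixed neighborhood of $K_1\cup K_2$. So $[a_t,h]^{-1}\exp(tH)$ is generated away from that set, and Proposition 4.1 gives (a) for $\exp(tH)$.

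For (b), we prove the following by induction on $j=0,\dots,m$. For every $\varepsilon>0$ and all small $t$, the approximations $k$ of $\exp(tH)$ can be chosen with support in $(1+\varepsilon)\mathcal B_2$, and commuting with $R$ outside
$$E_j(\varepsilon)=\{|\eta_i|\le\varepsilon\text{ for all }i\le j\}.$$
The case $j=0$ has just been proved.

Suppose the statement holds for $j$. By Proposition 4.1, choose $h\in\Gamma$ supported in $\eta_{j+1}>0$ that moves $2\mathcal B_2\cap\{\eta_{j+1}\ge\varepsilon/2\}$ off $2\mathcal B_2$. Then take $t$ small, and set
$$k'=RkR,\qquad d=k'k^{-1},\qquad e=[k,h],\qquad \tilde k=e\,d\,e^{-1}k^2 .$$
All these maps are close to the identity. As $k\to\exp(tH)$ we have $d\to\mathrm{Id}$, so $\tilde k\to\exp(2tH)$.

Near $K_1\cup K_2$, and outside $E_j(2\varepsilon)$, we have $\tilde k=k^2$. Where $\eta_{j+1}\ge\varepsilon$, we may replace $e$ by $k$, which gives $\tilde k=kk'$. Where $\eta_{j+1}\le-\varepsilon$, we may replace $e$ by the identity, which gives $\tilde k=k'k$. Since $R(kk')R=k'k$, the map $\tilde k$ commutes with $R$ outside $E_{j+1}(2\varepsilon)$. This completes the induction.

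Finally, the hypotheses hold for a compact neighborhood of each $\exp(tH)K_1$. We can therefore divide $[0,1]$ into short steps and compose the approximations. In (b), first choose $\varepsilon$ so small that the flow keeps $\{|\eta|\ge\beta\}$ away from $E_m(2\varepsilon)$. ∎

## 5. The mirror

The mirror depends on a large constant $\varrho$ and a small parameter $\delta$, which is chosen last. **From now on, states and gains are measured in units of $\delta$, and Hamiltonians in units of $\delta^2$.** Coordinates on boxes are not rescaled. Limits are taken as $\delta\to0$. A bounded set of states then lies in any fixed unscaled neighborhood of $0$, and $T$ converges to $(y,\eta)\mapsto(y+\eta,\eta)$.

Choose $P(\xi)\ge0$ on an interval $[\xi_*,\infty)$ so that $P^2$ is smooth with positive derivative, $P(\xi_*)=0$, $P(0)=1$, and $P=e^\xi$ for large $\xi$. Set
$$t_-(\eta)=\int_{\xi_*}^0(P^2-|\eta|^2)_+^{-1/2}d\xi,\qquad t_+(\eta)=\int_{\xi_*}^\infty(P^2-|\eta|^2)_+^{-1/2}d\xi .$$
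The function $|\eta|t_+(\eta)$ is bounded. By Lemma 3.1 we can arrange that
$$t_-(\eta)=\tfrac12\quad\text{for }|\eta|\le2\beta_0.\tag{5.1}$$
We take $\beta_0>0$ much smaller than the unscaled radius of $\mathcal B_0$.

Let $o=-\varrho e_0$ and $r=|\mathbf x-o|$. The *mirror* is the metric
$$\mathsf n(r)^2|d\mathbf x|^2,\qquad \mathsf n(r)=\delta P_\delta\big((r-\varrho)/\delta\big).$$
Here $P_\delta$ is non-decreasing and is obtained from $P$ by two changes.

- It levels off to the constant $1/\delta$ within a bounded distance of $\xi=\log(1/\delta)$. The metric is then Euclidean outside a thin layer.
- It equals $1$ near $\xi=0$, with $0\le P_\delta'\le2P'$ there. The metric is then flat in a very thin shell around $r=\varrho$, and $\delta\mathbf x$ are isometric coordinates in that shell.

Since $(r\mathsf n)'\ge\mathsf n$, the second change can be made on so short an interval that it does not affect the limits below. The degeneracy at $\xi_*$ will be removed in Section 6.3.

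### 5.1. Reflection

Consider a geodesic that leaves the layer along a line at distance $L$ from $o$. Between its apsis, the point closest to $o$, and infinity, it sweeps the angle
$$\vartheta(L)=\int\frac{L}{r}\,(r^2\mathsf n^2-L^2)_+^{-1/2}dr .$$
This function is smooth and odd. Splitting the integral at the outer edge of the layer gives, locally uniformly in $\eta$,
$$\vartheta(L)=\frac L\varrho+\frac\delta\varrho\big(|\eta|t_+(\eta)+o(1)\big),\qquad L=\varrho\delta|\eta| .\tag{5.2}$$

Let $\mathcal R_\vartheta$ rotate each line about the origin, in the plane containing both, backwards through the angle $\vartheta(d_0)$. It is a flow of type (L). With $U$ from (4.2) and $\vartheta_0(L)=L/\varrho$, set
$$V=U\mathcal R_\vartheta T^{-\varrho},\qquad W=U\mathcal R_{\vartheta_0}T^{-\varrho}.$$
The map $T^{-\varrho}$ puts $o$ at the origin, and $\mathcal R_\vartheta$ turns an outgoing line into the direction of its apsis. A geodesic and its reverse have the same apsis and opposite angular momenta. So if $s$ and $\sigma s$ are their outgoing lines, (4.2) gives
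$$V\sigma=RV.\tag{5.3}$$

Before rescaling, $W$ is independent of $\delta$, and
$$dW_0(y,\eta)=(y,\eta-y/\varrho).$$
Also $V=\exp(S_\delta)W$, where $S_\delta$ is an admissible function of $d_0\circ U^{-1}$, normalized by $S_\delta(0)=0$. By (5.2),
$$\exp(S_\delta)(y,\eta)\to(y-t_+(\eta)\eta,\ \eta).\tag{5.4}$$
In the limit, $Vs$ consists of the transversal position and momentum of the geodesic at its apsis.

**Lemma 5.1.** *For each $\Lambda'$ and all small $\delta$ there is $\tilde V\in\Gamma$, equal to $V$ on $|s|\le\Lambda'$, with*
$$|\tilde Vs-s|\le C_0|s|/\varrho+C\quad\text{for all }s.$$
*Here $C_0$ is independent of $\varrho$, and both constants are independent of $\Lambda'$ and $\delta$.*

*Proof.* Cut off a generating function of $W$ in a small unscaled ball. This gives an element of $\operatorname{Ham}(\mathcal B_1)$ that equals $W$ near $0$ and moves $s$ by at most $C_0|s|/2\varrho$. By Lemma 4.2, some $\tilde W\in\Gamma$, independent of $\delta$, equals $W$ near $0$ and moves $s$ by at most $C_0|s|/\varrho$.

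By (5.2), $|\nabla S_\delta|\le C$ on any fixed ball once $\delta$ is small. The same bound, with a larger $C$, holds after cutting off $S_\delta$ at a large radius. Approximate the resulting flow by Lemma 4.3(a), with $K_1$ a large ball and $K_2=\emptyset$, and compose with $\tilde W$. ∎

### 5.2. Geodesics from the flat shell

Let $\ell$ be an oriented line, in the coordinates $\delta\mathbf x$, passing near the origin. Continue it as a geodesic, and let $Y(\ell)$ be the image of its outgoing line under $V$. We exclude the geodesics heading straight towards $o$. If $\ell$ passes through the origin with unit direction $(\theta_0,\eta)$, then uniformly
$$Y(\ell)\to(\mp t_-(\eta)\eta,\ \eta)\quad\text{for }\pm\theta_0\ge0.\tag{5.5}$$
Fix $K=\{|y|\le y_0,\ |\eta|\le2\}$ containing these limits in its interior.

The lines through the origin with $\theta_0>0$ and $|\eta|\le\beta_0$ give a Lagrangian disc $D_\delta$. By (5.1), it converges to
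$$D=\{(-\eta/2,\eta):|\eta|\le\beta_0\}.$$

**Lemma 5.2.** *The map $k_\delta=RT\,YRY^{-1}$ is admissible near $D_\delta$. It converges smoothly to the identity on a fixed neighborhood of $D$.*

*Proof.* On the lines in question, $Y=VJ^{-1}$, where
$$J=T^{\delta\varrho}\mathcal R_{\vartheta_1}T^{-\varrho},\qquad\vartheta_1(L)=\int_\varrho^\infty\frac{L\,dr}{r\sqrt{r^2\mathsf n^2-L^2}}-\arcsin\frac L{\delta\varrho}.$$
Along these flows, the unscaled positions are $O(\delta)$ and the angles are at most $2\beta_0$. So the lines stay in $\mathcal B_0$, and $J$ is admissible. Hence $k_\delta$ is admissible.

A geodesic with $Y(\ell)=(y,\eta)$ near $D$ crosses the shell transversally. The line $\ell$ meets $x=0$ at the transversal position $\delta(y+t_-(\eta)\eta+o(1))$ in the original coordinates, and its transversal direction is $\eta+o(1)$. The convergence is smooth, since the integrals defining the angles are smooth in $|\eta|^2<1$. The map $R$ keeps the position and reverses the transversal direction. By (5.1), $YRY^{-1}$ therefore converges to $(y,\eta)\mapsto(y+\eta,-\eta)$. This involution is also the limit of $RT$. ∎

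## 6. Cancellation

### 6.1. Placing the copies

Set $c=\beta_0/(4\sqrt m)$. Write $T=\exp E$, where $E=(1-\theta_0)/\delta^2\to|\eta|^2/2$.

Let $\Xi$ be smooth, even and convex, with $\Xi'=0$ on $[0,c/8]$ and $\Xi'=1$ on $[c/4,\infty)$. Let $Z$ be smooth and odd, supported in $[-c/2,c/2]$, and linear with positive slope on $[-c/4,c/4]$. Define
$$H_k=\frac{\Xi(\eta_k+\delta E)-\Xi(\eta_k-\delta E)}{2\delta}+\frac{Z(\eta_k+\delta E)+Z(\eta_k-\delta E)}2 .$$
These are odd functions of $\eta$ alone. They are admissible on bounded sets by Section 4.2. On such sets, for small $\delta$,
$$H_k=E\quad\text{where }\eta_k\ge c.\tag{6.1}$$
Moreover, $H_k\to\hat H_k=\frac12|\eta|^2\Xi'(\eta_k)+Z(\eta_k)$. If $Z$ is small in $C^1$, then $\partial\hat H_k/\partial\eta_k>0$ on $|\eta|\le2$.

For $\alpha\in\{0,1\}^m$ and positive integers $N_k$, set
$$H_\alpha=\sum_k2N_k\alpha_kH_k,\qquad\Phi_\alpha=\exp H_\alpha .$$
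The maps $\Phi_\alpha$ commute with $T$ and $R$. The limit $\hat H_\alpha$ equals a linear function $v_\alpha\cdot\eta$ near $\eta=0$.

Choose $1\ll N_1\ll\dots\ll N_m$. Then for each $t\in[0,1]$ the sets
$$\exp\big(t\hat H_\alpha+(1-t)v_\alpha\cdot\eta\big)K\tag{6.2}$$
are pairwise disjoint. To see this, compare their $y_k$ coordinates at the same $\eta$, where $k$ is the last index at which the two multi-indices differ. At $t=0$ even their projections to the $y$ space are disjoint.

Let $\iota_\alpha$ be the rotation about $o$ that turns $e_0$ towards $v_\alpha$ through the angle $\delta|v_\alpha|/\varrho$. It is an isometry of the mirror. We have
$$I_\alpha:=V\iota_\alpha V^{-1}=\exp L_\alpha,$$
where $L_\alpha$ is a multiple of $(\lambda p)\circ U^{-1}$. By Section 4.2, $L_\alpha$ is admissible and odd, and it converges smoothly to $v_\alpha\cdot\eta$.

**Lemma 6.1.** *There are $\beta\in(0,c/4)$ and $\Theta_\delta\in\Gamma$ such that:*

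*(a) $\Theta_\delta=\Phi_\alpha I_\alpha^{-1}$ near $I_\alpha K$ for every $\alpha$;*

*(b) $\Theta_\delta$ commutes with $R$ on $|\eta|\ge\beta$;*

*(c) $\Theta_\delta$ converges uniformly to a compactly supported diffeomorphism that is the identity on $|\eta|\le4\beta$.*

*Proof.* We move the set $I_\alpha K$ along the path $\exp(tH_\alpha)\exp(-tL_\alpha)$. Divide $[0,1]$ into short steps, independently of $\delta$, and in each step move the sets one at a time. The step starting at time $t$ consists of the flow of $-\chi\,L_\alpha\circ\exp(-tH_\alpha)$ followed by the flow of $\chi H_\alpha$. Here the cutoff $\chi$ is even in $\eta$, equals $1$ near the region swept by the set being moved, and vanishes near the other sets. By (6.2), $\chi$ can be chosen independently of $\delta$.

The composition of these finitely many flows satisfies (a) and converges. In the limit, the two Hamiltonians in each step are opposite near the invariant set $\eta=0$. This gives (c) for some $\beta$.

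Initially, each set can be moved off $\overline{\mathcal B}_1$ by a translation in $\eta$ that is cut off away from the other sets. By conjugation, the hypothesis of Lemma 4.3 holds at every later stage too. Replace each flow by an approximation from Lemma 4.3(b), with a sufficiently small error and a sufficiently small exceptional neighborhood of $\eta=0$. ∎

### 6.2. The nearly axial directions

**Lemma 6.2.** *There are $\kappa_\delta\in\Gamma$, supported in $K$ and converging uniformly to the identity, that equal $k_\delta$ near $D_\delta$ and commute with $R$ on $|\eta|\ge\beta$.*

*Proof.* We have $y\cdot\eta<0$ on $D\setminus0$. So we can write $\eta_1=F_0+F_1$ near $D$, with $F_i\in C_0^\infty(K^{\rm int})$ and
$$\operatorname{supp}F_0\subset\{|\eta|<\beta/2\},\qquad\operatorname{supp}F_1\subset\{y\cdot\eta<0\}.$$
Fix a small $t>0$. By Proposition 4.1, choose $h_i\in\Gamma$ converging to $\exp(tF_i)$, supported in fixed compact subsets of the same open sets. Put $h=h_0h_1$. The function $y_1+\eta_1/2$ vanishes on $D$ and exceeds $t/2$ on $D'=h(D_\delta)$.

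Let $O$ be a small convex neighborhood of $D$ on which that function is less than $t/4$. By Lemma 5.2, cutting off a generating function of $k_\delta$ gives $\psi_\delta\in\operatorname{Ham}(O)$ that equals $k_\delta$ near $D_\delta$ and converges to the identity. Choose $b\in\Gamma$, supported outside $\overline O$, that moves $D'$ off $\overline{\mathcal B}_1$. Then let $a'\in\Gamma(\mathcal B_1)$ be a very close approximation of $\psi_\delta$ from Lemma 4.2, and set $a=b^{-1}a'b$. The map $a$ equals $k_\delta$ near $D_\delta$, is the identity near $D'$, and converges to the identity.

Set
$$u=[a,h_1],\qquad\kappa_\delta=[a,h]\,RuR.$$
By (4.1), $u$ is supported in a fixed compact subset of $\{y\cdot\eta<0\}$. Thus $RuR$ commutes with $u$ and is the identity near $D_\delta$. Near $D_\delta$ we get $\kappa_\delta=[a,h]=a=k_\delta$.

On $|\eta|\ge3\beta/4$ the factor $h_0$ has no effect, so $[a,h]=u$ there. Hence on $|\eta|\ge\beta$ we have $\kappa_\delta=uRuR$, which commutes with $R$. The statements on support and convergence follow from (4.1) and $a\to\mathrm{Id}$. ∎

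The maps $I_\alpha\kappa_\delta I_\alpha^{-1}$ belong to $\Gamma$ and have disjoint supports. Define two elements of $\Gamma$ by
$$\Psi_1=\Theta_\delta\Big(\prod_\alpha I_\alpha\kappa_\delta I_\alpha^{-1}\Big)\tilde V,\qquad\Psi_2=\Theta_\delta\tilde V .$$
With $C$ independent of $\Lambda'$ and $\delta$, they satisfy
$$|\Psi_is-s|\le C_0|s|/\varrho+C.\tag{6.3}$$

### 6.3. The metric

*The mirror box.* Modify $P_\delta$ where $P\le\beta/2$ so that it becomes smooth, positive and non-decreasing on $\mathbf R$. Map the box $-1\le x\le3$ into the mirror by
$$(x,y)\mapsto o+(\varrho+x)\big(\cos(z/\varrho)\,e_0+\sin(z/\varrho)\,e_m\big)+\sum_{k<m}y_ke_k$$
for $x\le1$, and by the identity for $x\ge2$. Interpolate between the two with a cutoff in $x$. This map is $O(1/\varrho)$ close to the identity in $C^\infty$. The pulled back metric $g_0$ is independent of $z$ except for $1\le x\le2$.

Multiply $g_0$ by $e^{2\omega}$, where
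$$\omega=\omega_r+(z/\delta)\,q(\xi_\beta-x/\delta),\qquad P(\xi_\beta)=\beta.\tag{6.4}$$
The radius $r(x)$ equals a small constant $r_2$ on $[1,2]$, and equals $r_0$ outside a compact subset of $(1/2,3)$. We call the part $1/2\le x\le3$ the *link*.

*The arms.* Arm $i$, for $i=1,2$, consists of a mirror box, three relays, and a tube realizing $\Psi_i$. The relays undo the flight from $x=0$ to $x=3$. So an outgoing line of the mirror with bounded state $s$ leaves the arm with state $\Psi_is$.

*The middle.* This is the box $0\le x\le1$ with the metric $e^{2\omega}|d\mathbf x|^2$, where
$$\omega=\omega_{r_0}+\varepsilon_0\,\delta\,b(x)\,z\,q(|y|/\delta-\Lambda_0).\tag{6.5}$$
Here $b\ge0$ is a fixed non-zero function in $C_0^\infty(0,1)$, and $\varepsilon_0$ is a small constant depending only on $b$. Choose $\Lambda_0$ so large that the middle acts as $T$ on all the sets $T^j\Phi_\alpha K$ with $0\le j\le2N_m$.

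Join arm 1, the middle, and the mirror image of arm 2. We describe each arm in its own coordinates. A geodesic leaving one arm with state $s$, on which the middle acts as $T$, enters the other arm as the reverse of the outgoing state $RTs$.

*Extension to $\mathbf R^n$.* We now have a metric on a box, strictly monotone near its whole boundary. Embed the box in $\mathbf R_z\times S^{n-1}=\mathbf R^n\setminus0$, using an embedding of the other $n-1$ variables in the sphere. The Euclidean metric $g_E=e^{2z}(dz^2+g_{S^{n-1}})$ is strictly monotone.

Extend our metric slightly and glue it to $g_E$ by a partition of unity on the sphere. Just above $z=1$, interpolate monotonically in $z$ to a large multiple of $g_E$. Just below $z=-1$, interpolate to a small multiple of $g_E$. The result is a smooth metric $g$ on $\mathbf R^n$, strictly monotone outside the box. Near the origin, $\partial_z$ is the radial vector field and (3.3) is read as a Lie derivative. After a dilation, $g$ is Euclidean outside a compact set.

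*Order of the constants.* We choose $r_2$ and then $\varrho$ as in Section 7. Next come $N_k$, $\beta$ and $\Lambda_0$, and then a large $\Lambda\gg\Lambda_0$, also specified in Section 7. We set $\Lambda'=4(\Lambda+C)$, with $C$ from (6.3). Finally we choose $\delta$.

**Lemma 6.3.** *Let $s=(y,\eta)$ with $|s|\le\Lambda$ and $|\eta|\ge3\beta$. A geodesic entering an arm as the reverse of the outgoing state $s$ leaves it with state $Rs$.*

*Proof.* It reaches the mirror as the reverse of the line $\Psi_i^{-1}s$. By Lemmas 6.1 and 6.2, $V\Psi_i^{-1}s$ has momentum at least $3\beta-o(1)$. So the geodesic turns where $P\ge2\beta$, and stays where (6.4) vanishes. Now apply (5.3), and use that the remaining factors of $\Psi_i$ commute with $R$ at these states. ∎

### 6.4. The imaging property

Let $B$ be a ball about the origin in the flat shell. Its radius is chosen after $\delta$, so small that $Y(\ell)$ lies in the neighborhoods specified above for all the chords used below.

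Let $j_{1,\alpha}:B\to\mathbf R^n$ be $\iota_\alpha$ in the first mirror. Let $j_{2,\alpha}$ be the reflection $x\mapsto-x$ followed by $\iota_\alpha$ in the second mirror. These are $2^n$ isometric embeddings with disjoint images.

**Proposition 6.1.** *Let $\ell$ be an oriented chord of $B$ with unit direction $(\theta_0,\dots,\theta_m)$.*

*(a) If $|\theta_k|\ge2c$ for some $k\ge1$, and $\alpha$ and $\alpha'$ differ only in the $k$-th entry, then $j_{i,\alpha}\ell$ and $j_{i,\alpha'}\ell$ lie on the same oriented geodesic.*

*(b) If $|\theta_k|<2c$ for all $k\ge1$, then $j_{1,\alpha}\ell$ and $j_{2,\alpha}\ell$ lie on the same oriented geodesic.*

*Proof.* By Lemma 6.1(a), the geodesic containing $\iota_\alpha\ell$ leaves arm 1 with state $\Phi_\alpha\kappa_\delta Y(\ell)$. In arm 2, it leaves with state $\Phi_\alpha Y(\ell)$.

(a) We may assume $\theta_k\ge2c$ and $\alpha_k=0$. The geodesics containing the two chords leave arm $i$ with states $\Phi_\alpha s$ and $\Phi_{\alpha'}s$, for the same $s\in K$. By (5.5), $s$ has $\eta_k>c$, so (6.1) gives
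$$\Phi_{\alpha'}s=T^{2N_k}\Phi_\alpha s.$$
By Lemma 6.3, a crossing of the middle followed by a reflection applies $R\cdot RT=T$ to the outgoing state. After $2N_k$ crossings, the first geodesic therefore leaves arm $i$ with the same state as the second. Hence the two geodesics coincide.

(b) We may assume $\theta_0>0$. Then $Y(\ell)$ is near $D_\delta$, where $\kappa_\delta=k_\delta$. The geodesic containing $j_{1,\alpha}\ell$ enters arm 2 as the reverse of the outgoing state
$$RT\,\Phi_\alpha k_\delta Y(\ell)=\Phi_\alpha RT\,k_\delta Y(\ell)=\Phi_\alpha Y(R\ell).$$
So its reverse contains $\iota_\alpha R\ell$, and the geodesic itself contains $j_{2,\alpha}\ell$. ∎

## 7. Absence of trapping. Proof of Theorem 2.1

### 7.1. Where losses occur

The metric is monotone outside the two links and the two tubes realizing $\Psi_i$.

In the limit $\varrho=\infty$, the link is monotone, and its passages of zero gain are straight lines in the narrowed core. Fix $r_2$ so small that these lines, after the three relays, have states in $\mathcal B/2$. The compactness argument of Lemma 3.4 then shows the following for large $\varrho$. The link contains no geodesic of infinite length. Each of its passages has positive gain, except for transits that continue through the relays to a state $s\in\mathcal B$.

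Such a transit loses at most $C_0|s|/\varrho$, after increasing $C_0$ independently of $\varrho$. Indeed, $\partial_zg_0=O(1/\varrho)$ in $C^\infty$, and $(\partial_zg_0)(\partial_x,\partial_x)$ vanishes on the axis by the symmetry $z\mapsto-z$.

Call a passage of the middle a *central crossing* if one of its end states lies in $\mathcal B$. It is then a transit, and its two end states have comparable norms. Let $|s|$ denote the larger one. By (T1) and (T2), every passage of a link or tube with a loss is joined by transits to an adjacent central crossing. We attach the loss to that crossing. By (6.3),
$$\text{total attached loss}\le4C_0|s|/\varrho+C.\tag{7.1}$$

In the middle, (6.5) gives $|\nabla\omega|\le C\varepsilon_0|y|$ and $\partial_z\omega\ge\varepsilon_0b(x)(|y|-(\Lambda_0+1)\delta)$ for $|y|\le r_0$. A central crossing therefore deviates from a straight line by $O(\varepsilon_0\delta|s|)$. The integral of $b|y|$ along a straight line is bounded below by a positive multiple of $\delta|s|$. Hence, by (3.3),
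$$\text{gain of the crossing}\ge c_0|s|-C,\tag{7.2}$$
where $c_0>0$ depends only on $b$ and $\varepsilon_0$. This gain is also non-negative.

Fix $\varrho$ so that $4C_0/\varrho\le c_0/100$. Fix $\Lambda$ so that the constants in (7.1) and (7.2) satisfy $C\le c_0\Lambda/100$. Call a central crossing *large* if $|s|\ge\Lambda$, and *small* otherwise. The gain of a large crossing exceeds, by at least $c_0\Lambda/2$, its own attached losses together with those of two small crossings.

### 7.2. Small crossings

**Lemma 7.1.** *Between two consecutive central crossings that are both small, the net loss is $o(1)$. Moreover, there are $N$ and $c_1>0$ such that, for small $\delta$, the net gain across any $N$ consecutive small central crossings is at least $c_1$.*

*Proof.* Suppose the first crossing ends as the reverse of the outgoing state $s$, and the second begins with the outgoing state $s'$. If either has $|\eta|\ge3\beta$, then $s'=Rs$ by Lemma 6.3, and the net gain between the crossings is zero.

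Otherwise, Lemmas 6.1(c) and 6.2 give $V\Psi_i^{-1}s=s+o(1)$, and likewise for $s'$. In the part $x\le1$ of a mirror box, $G$ is $\varrho^{-1}$ times the angular momentum about $o$ in the $(x,z)$ plane. For an outgoing line $(y,\eta)$, this equals $\eta_m-y_m/\varrho+o(1)$. By (5.4), that is the last momentum component of its image under $V$, up to $o(1)$. Thus $G$ changes by $o(1)$ between the middle and the mirror, on the way in and on the way out. There are no other losses between the two crossings. This proves the first statement.

Take $N>2+2\Lambda/\beta$, and suppose the second statement fails along a sequence $\delta\to0$. Then each of the $N$ crossings, and each excursion between them, has gain $o(1)$. Pass to a subsequence along which all the end states converge.

By (6.5), the rescaled crossings converge to solutions of
$$\ddot y=\varepsilon_0b(x)\nabla\big(z\,q(|y|-\Lambda_0)\big).$$
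Since their gain is zero, they stay in $|y|\le\Lambda_0$ wherever $b\ne0$. So they are straight lines.

Consider an excursion not covered by Lemma 6.3. It enters the mirror and crosses the flat shell transversally, with limiting transversal momentum of length $|\eta|\le3\beta$. In the coordinates $\mathbf x/\delta$, it converges to a geodesic of
$$P(x)^2e^{2zq(\xi_\beta-x)}|d\mathbf x|^2 ,$$
with $P$ modified as in Section 6.3. If $|\eta|<\beta$, this geodesic enters $x<\xi_\beta$ and has positive gain, which is impossible. Hence $|\eta|\ge\beta$, and it is reflected without entering that region. By continuous dependence and (5.4), $s'=Rs$ in the limit.

The limiting outgoing states therefore have the form $(y+j\eta,\eta)$, $0\le j<N$, with $|\eta|\ge\beta$. They cannot all have norm at most $\Lambda$. This contradiction proves the lemma. ∎

### 7.3. End of the proof

Fix $\delta$ small. Between large crossings, divide each run of small crossings into groups of $N$ and a remainder. Each group gains at least $c_1/2$, including the excursion that follows it. The remainder loses $o(1)$. The adjacent large crossings cover this loss and the losses at the ends of the run, with a fixed surplus. Thus $G$ is unbounded along any geodesic with infinitely many central crossings. Since $G$ is bounded over the box, no such geodesic exists.

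Suppose some geodesic ray is bounded. Its limit set contains a bounded recurrent geodesic $\gamma$. Being a central crossing is an open condition, so if $\gamma$ had one, it would have infinitely many. Hence it has none.

The geodesic $\gamma$ cannot remain in a single tube or link. All its passages through them have non-negative gain, and the metric is monotone elsewhere. By recurrence, all these gains vanish. Therefore $\gamma$ does not leave the box and makes no passage through a link. Each of its passages through the middle, the relays or the tubes for $\Psi_i$ would be a transit. Successive transits lead to a link, so there are no such passages either.

It follows that $\gamma$ lies in a mirror box, in the set where (6.4) vanishes to infinite order. It is then a geodesic of $\mathsf n(r)^2|d\mathbf x|^2$. But $(r\mathsf n)'>0$, so this metric has no bounded complete geodesic. This contradiction shows that $g$ is non-trapping.

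Finally, give $j_{i,\alpha}$ the parity of $i+\alpha_1+\dots+\alpha_m$, and number the embeddings accordingly. For each oriented chord $\ell$, Proposition 6.1 divides its $2^n$ images into pairs of opposite parity, with each pair lying on one oriented geodesic. This completes the proof of Theorem 2.1. ∎

## References

[1] S. Amar, *A simple manifold with no convex foliation in three dimensions and above*, arXiv:2611.39351.

[2] A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.

[3] P. Berger and D. Turaev, *Generators of groups of Hamiltonian maps*, arXiv:2210.14710.

[4] A. L. Besse, *Manifolds all of whose Geodesics are Closed*, Springer, 1978.

[5] J. Boman, *An example of non-uniqueness for a generalized Radon transform*, J. Anal. Math. 61 (1993).

[6] D. Burago and S. Ivanov, *Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics*, Geom. Topol. 20 (2016).

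[7] D. B. A. Epstein, *The simplicity of certain groups of homeomorphisms*, Compositio Math. 22 (1970).

[8] S. Holman and G. Uhlmann, *On the microlocal analysis of the geodesic X-ray transform with conjugate points*, J. Differential Geom. 108 (2018).

[9] J. Ilmavirta, J. Lehtonen and M. Salo, *Geodesic X-ray tomography for piecewise constant functions on nontrapping manifolds*, Math. Proc. Cambridge Philos. Soc. 168 (2020).

[10] S. R. Jathar and J. Railo, *Double fibration transforms: geometry and microlocal analysis*, arXiv:2611.01760.

[11] B. Kazandjian, E. Pozzoli and M. Sigalotti, *Orbits and attainable Hamiltonian diffeomorphisms of mechanical Liouville equations*, arXiv:2509.24960.

[12] M. Mazzucchelli, M. Salo and L. Tzou, *A general support theorem for analytic double fibration transforms*, preprint, 2023.

[13] F. Monard, P. Stefanov and G. Uhlmann, *The geodesic ray transform on Riemannian surfaces with conjugate points*, Comm. Math. Phys. 337 (2015).

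[14] R. G. Mukhometov, *The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry*, Dokl. Akad. Nauk SSSR 232 (1977).

[15] G. P. Paternain, M. Salo and G. Uhlmann, *Tensor tomography on surfaces*, Invent. Math. 193 (2013).

[16] G. P. Paternain, M. Salo and G. Uhlmann, *Geometric Inverse Problems, with Emphasis on Two Dimensions*, Cambridge University Press, 2023.

[17] G. P. Paternain, M. Salo, G. Uhlmann and H. Zhou, *The geodesic X-ray transform with matrix weights*, Amer. J. Math. 141 (2019).

[18] V. A. Sharafutdinov, *Integral Geometry of Tensor Fields*, VSP, 1994.

[19] P. Stefanov and G. Uhlmann, *Integral geometry of tensor fields on a class of non-simple Riemannian manifolds*, Amer. J. Math. 130 (2008).

[20] P. Stefanov and G. Uhlmann, *The geodesic X-ray transform with fold caustics*, Anal. PDE 5 (2012).

[21] G. Uhlmann and A. Vasy, *The inverse problem for the local geodesic ray transform*, Invent. Math. 205 (2016).
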